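\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\newtheorem*{notation*}{Notation and Terminology}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\N}{\operatorname{N}}
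\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title[Kawaguchi-Silverman conjecture for subquotients]
{Kawaguchi-Silverman conjecture for invariant subvarieties and their quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety over $\Qb$ admitting an int-amplified endomorphism, and let $f$ be any surjective endomorphism of $X$.
We determine the arithmetic degree of \emph{every} point of $X$, whether or not its orbit is dense.
More precisely, we prove the Kawaguchi-Silverman conjecture for the restriction of $f$ to every invariant subvariety, with the exact order of growth of the height when the dynamical degree exceeds one.
We also prove the conjecture for every dominant \emph{rational} self-map which is a quotient of such a restriction.
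These subvarieties and quotients may be arbitrarily singular and need not admit an int-amplified endomorphism.
The proofs rest on Gromov's theorem on groups of polynomial growth and on bend-and-break for foliations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a surjective endomorphism of a projective variety $X$ over $\Qb$.
Fix an ample divisor $H$ and an associated Weil height $h_X\ge 1$.
The \emph{degree sequence}, the \emph{first dynamical degree} and the \emph{arithmetic degree} are
$$d_n(f):=(f^n)^*H\cdot H^{\dim X-1},\quad \delta_f:=\lim_{n\to\infty}d_n(f)^{1/n},\quad \alpha_f(x):=\lim_{n\to\infty}h_X(f^n(x))^{1/n}.$$
We have $d_n(f)\asymp n^l\delta_f^n$ for some integer $l\ge0$, where $\asymp$ means that each side is bounded by a constant multiple of the other.
The last limit exists and $\alpha_f(x)\le\delta_f$; see \cite{KS-TAMS}.
The same formulas are used for a dominant rational self-map and a point whose orbit avoids the indeterminacy locus. In that case the existence of $\alpha_f(x)$ is part of the following conjecture of \cite{KS-R}.

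\begin{conjecture}[Kawaguchi-Silverman Conjecture = KSC]\label{conj}
Let $f$ be a dominant rational self-map of a projective variety $X$ over $\Qb$.
If the orbit of $x\in X(\Qb)$ is well defined and Zariski dense, then $\alpha_f(x)$ exists and equals $\delta_f$.
\end{conjecture}

A surjective endomorphism $\I$ is \emph{int-amplified} if $\I^*L-L$ is ample for some ample divisor $L$.

\begin{remark}\label{rem-known}
The known cases of KSC closest to this paper are the following. In all of them $f$ is a surjective endomorphism.
\begin{itemize}
\item[(i)] $f$ is polarized, or $X$ is an abelian variety (\cite{KS-TAMS}, \cite{Sil}).
\item[(ii)] $X$ is a surface (\cite[Theorem 1.3]{MZ22}, after \cite{KS14} and \cite{MSS}).
\item[(iii)] $X$ is $\Q$-factorial, klt, and admits an int-amplified endomorphism.
Meng and Zhang \cite{MZ22} reduced this to a case of totally invariant ramification and settled smooth rationally connected threefolds.
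Matsuzawa and Yoshikawa \cite{MY} treated smooth rationally connected varieties, and Meng and Zhong \cite{MZg} proved (iii) in general.
\end{itemize}
\end{remark}

Case (iii)  concerns dense orbits only.
Any other orbit leads to a periodic subvariety, to which (iii) does not apply: its singularities are uncontrolled, and the int-amplified endomorphism of $X$ need not preserve it.
For instance, $T\times\PP^1\subseteq\PP^N\times\PP^1$ is invariant under $(t,z)\mapsto(t,z^2)$ for every subvariety $T$.
Our first main result covers all invariant subvarieties.
For a number field $K$ of definition, let $X(K,e)$ be the set of $x\in X(\Qb)$ with $[K(x):K]\le e$.

\begin{theorem}\label{main-sub}
Let $X$ be a projective variety over $\Qb$ admitting an int-amplified endomorphism.
Let $f$ be any surjective endomorphism of $X$, and let $W\subseteq X$ be any closed subvariety with $f(W)=W$ and $\delta_{f|_W}>1$.
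Then for all $K$ and $e$ there is a proper closed subset of $W$ outside which every $x\in W(K,e)$ satisfies
$$h_X(f^n(x))\asymp d_n(f|_W)\qquad(n\to\infty).$$
In particular, KSC holds for the restriction of $f$ to every invariant subvariety.
\end{theorem}

Thus two strengthenings of KSC also hold for $f|_W$: Shibata's conjecture on ample canonical heights \cite[Conjecture 1.3]{Shi}, and the non-density conjecture \cite[Conjecture 1.4]{MMSZ}.
Since $W$ is arbitrary, we get the whole function $\alpha_f$.

\begin{corollary}\label{cor-all}
Let $X$ and $f$ be as in Theorem \ref{main-sub}, defined over $K$.
\begin{itemize}
\item[(1)] For every $x\in X(\Qb)$ there are $k\ge0$ and $s\ge1$ such that the closure $W$ of the $f^s$-orbit of $f^k(x)$ is irreducible and $f^s(W)=W$.
We then have $\alpha_f(x)=(\delta_{f^s|_W})^{1/s}$.
If this number exceeds $1$, then $h_X(f^{sn}(x))\asymp d_n(f^s|_W)$.
\item[(2)] For all $t\ge1$ and $e\ge1$, the inequality $\alpha_f\le t$ holds at every point of the Zariski closure of $\{x\in X(K,e)\mid\alpha_f(x)\le t\}$.
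\end{itemize}
\end{corollary}

KSC does not pass formally to quotients, because the dynamical degree may drop.
Our second main result shows that in the present setting it does.

\begin{theorem}\label{main-quot}
Let $X$ and $f$ be as in Theorem \ref{main-sub}, and let $W$ be a closed subvariety with $f(W)=W$.
Let $\varphi:W\dashrightarrow V$ and $g:V\dashrightarrow V$ be dominant rational maps of projective varieties over $\Qb$ with $g\circ\varphi=\varphi\circ f|_W$.
Then KSC holds for $g$.
\end{theorem}

Concretely, each single coordinate along an orbit grows at the rate predicted by its degree.
For a rational function $u$ on $W$, let $\deg u$ be the $H$-degree of its polar divisor on the normalization of $W$.

\begin{corollary}\label{cor-fun}
Let $X,f,W$ be as in Theorem \ref{main-quot}, let $x\in W(\Qb)$ have dense orbit in $W$, and let $u\in\Qb(W)$ be non-constant. Then
$$\limsup_{n\to\infty}h_{\PP^1}\big(u(f^n(x))\big)^{1/n}=\limsup_{n\to\infty}\big(\deg(u\circ f^n)\big)^{1/n},$$
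where on the left $n$ runs over the integers for which $u$ is regular at $f^n(x)$.
\end{corollary}

The geometric input is the structure theorem below.
It is arranged so that each of its cases can be restricted to a subvariety which is invariant under $f$ alone.
A \emph{cover} is an equivariant generically finite surjective morphism from a normal projective variety.

\begin{theorem}\label{main-str}
Let $X$ be a complex projective variety with a surjective endomorphism $f$ and an int-amplified endomorphism $\I$.
After replacing $f$ and $\I$ by positive powers and $X$ by a cover, one of the following holds. All morphisms are equivariant for both $f$ and $\I$.
\begin{itemize}
\item[(1)] $\delta_f=1$, or $f$ is polarized.
\item[(2)] $X$ has a generically finite morphism onto an abelian variety.
\item[(3)] $X$ has morphisms onto varieties $Y$ and $Z$ of smaller dimension such that $X\to Y\times Z$ is generically finite onto its image.
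\item[(4)] $X$ has a morphism onto a normal variety $Y$ all of whose fibres are connected curves, and there are two distinct prime divisors $\Delta_1,\Delta_2$ dominating $Y$ with $f^{-1}(\Delta_i)=\I^{-1}(\Delta_i)=\Delta_i$.
\end{itemize}
\end{theorem}

\begin{remark}[\textbf{Methods and credits}]
Under klt hypotheses, finer structure theorems are in \cite{Yos}, \cite{MZg}, \cite{MYY} and \cite{MaZ}.
We use neither these nor the minimal model program.
Section \ref{sec-nil} adapts the classical argument that an expanding map forces polynomial growth of the fundamental group (cf.~\cite{Gro}).
Expansion holds here only on average, so we use the averaging argument of Coulhon and Saloff-Coste \cite{CSC}.
The use of minimal faces in Section \ref{sec-big}, and of two totally invariant divisors and eigenvalues on $\Pic^0$ in Lemma \ref{lem-two}, is modelled on \cite{MZ22}.
Lemma \ref{lem-ht} is essentially in \cite{KS-TAMS}, \cite{Mat} and \cite{Shi}.
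\end{remark}

\begin{remark}[\textbf{What is not proved}]
We do not prove KSC for all surjective endomorphisms: an int-amplified endomorphism of some ambient variety is essential to our method.
For the quotients in Theorem \ref{main-quot} we obtain the exponential rate, but not the polynomial factor $n^l$.
\end{remark}

\section{Preliminaries}

\begin{notation*}
Until the end of Section \ref{sec-quot} the base field is $\C$.
Varieties are irreducible.
We write $a_n\lesssim b_n$ if $a_n\le Cb_n$ for a constant $C$.
For a point we put $d_n=0$ and $\delta=1$.

Our projective varieties carry a list of surjective endomorphisms, either $f$ alone or the pair $f,\I$.
Induced endomorphisms are denoted by the same letters, with a subscript if necessary.
The following terms refer to every member $h$ of the list.
\begin{itemize}
\item A subset $\Sigma$ is \emph{invariant} if $h(\Sigma)=\Sigma$, and \emph{totally invariant} if $h^{-1}(\Sigma)=\Sigma$.
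\item A \emph{quotient} is the target of an equivariant surjective morphism.
\item A subfield $\C\subseteq\K\subseteq\C(X)$ is \emph{stable} if $h^*\K\subseteq\K$.
\item A local system $\LL$ on a dense Zariski open set is \emph{stable} if $h^*\LL\cong\LL$ on some dense Zariski open set.
\item \emph{After iteration} means after replacing each $h$ by a positive power.
\end{itemize}
A prime divisor is \emph{horizontal} for a morphism onto $Y$ if it dominates $Y$, and \emph{vertical} otherwise.
For a morphism $\sigma$ which is generically finite onto its image, $\Exc(\sigma)$ is the union of the contracted curves.
\end{notation*}

A surjective endomorphism $h$ of a projective variety $X$ is finite, and it is open if $X$ is normal.
It permutes the irreducible components of an invariant closed set.
The map $h^*$ is an automorphism of the real N\'eron-Severi space $\N^1(X)$, and both it and its inverse preserve nefness and bigness.

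\begin{lemma}\label{lem-deg}
Let $f$ be a surjective endomorphism of a projective variety $X$.
\begin{itemize}
\item[(1)] $d_n(f)\asymp\|(f^n)^*|_{\N^1(X)}\|$.
\item[(2)] If $Y$ is a quotient or an invariant subvariety, then $d_n(f_Y)\lesssim d_n(f)$.
\item[(3)] If $Y,Z$ are quotients and $X\to Y\times Z$ is generically finite onto its image, then $d_n(f)\asymp d_n(f_Y)+d_n(f_Z)$.
Hence $d_n(f)\asymp d_n(f_Y)$ or $d_n(f)\asymp d_n(f_Z)$.
\end{itemize}
\end{lemma}

\begin{proof}
The class $H$ is interior to $\Nef(X)$, and on this cone $L\mapsto L\cdot H^{\dim X-1}$ is comparable to a norm. This gives (1).
Then (2) follows by restriction, or by the injectivity of pullback on $\N^1$.
In (3), the sum $B$ of the pullbacks of ample divisors is big, so $(f^n)^*B\cdot H^{\dim X-1}\asymp d_n(f)$.
The last assertion holds because the sequences $n^l\delta^n$ are totally ordered by $\lesssim$.
\end{proof}

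By \cite[Theorems 1.1 and 3.3]{Men}, $\I$ is int-amplified if and only if all eigenvalues of $\I^*|_{\N^1(X)}$ have modulus $>1$, if and only if $\I^*B-B$ is big for some big class $B$.
So this property passes to invariant subvarieties, quotients and covers.
With $d=\dim X$, the projection formula gives some $0<\theta<1$ such that
\begin{equation}\label{eq-exp}
H\cdot((\I^n)^*H)^{d-1}=(\deg\I)^n\,(\I^*)^{-n}H\cdot H^{d-1}\lesssim(\theta^2\deg\I)^n .
\end{equation}
The periodic points of $\I$ are Zariski dense \cite[Theorem 5.1]{Fak}. If $X$ is normal, its Albanese morphism is surjective \cite[Theorem 1.8]{Men}.

The next lemma is Nakayama's Chow reduction; see \cite[Proposition 7.1 and Theorem 7.2]{MZ22}. It also holds over $\Qb$.

\begin{lemma}\label{lem-chow}
Let $\K\subseteq\C(X)$ be a stable subfield.
Then there are a birational cover $X'\to X$ and an equivariant equidimensional morphism from $X'$ onto a normal projective variety $Y$, with connected fibres, such that $\C(Y)$ is the algebraic closure of $\K$ in $\C(X)$.
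\end{lemma}

\begin{lemma}\label{lem-cover}
A stable local system with finite monodromy becomes trivial on a finite cover.
\end{lemma}

\begin{proof}
Let $\sigma:X'\to X$ be the normalization of $X$ in the Galois covering given by the kernel of the monodromy.
The pullback of $\LL$ by $h\circ\sigma$ is trivial on a dense Zariski open set.
So $h\circ\sigma$ lifts to a rational self-map of $X'$, which is a morphism by the universal property of normalization.
\end{proof}

\begin{lemma}\label{lem-tot}
Let $X$ be normal.
\begin{itemize}
\item[(1)] If $h^{-1}(\Sigma)\subseteq\Sigma$ for each $h$, then the closure $\overline\Sigma$ is totally invariant.
\item[(2)] If $\sigma:X\to X_1$ is equivariant and generically finite onto its image, then $\Exc(\sigma)$ is a totally invariant proper closed subset.
\item[(3)] If $\pi:X\to Y$ is a quotient map with connected fibres $X_y$, then $h(X_y)=X_{h(y)}$ for every $y$.
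\end{itemize}
\end{lemma}

\begin{proof}
(1) As $h$ is open, $h^{-1}(\overline\Sigma)\subseteq\overline\Sigma$. The chain $h^{-n}(\overline\Sigma)$ stabilizes, and $h$ is surjective.

(2) A curve $C$ is contracted if and only if $h(C)$ is, and $h^{-1}(C)$ has pure dimension one.

(3) The fibre $X_y$ is open and closed in $h^{-1}(X_{h(y)})$. So its image is open and closed in $X_{h(y)}$.
\end{proof}

\section{Polynomial Growth of Monodromy Groups}\label{sec-nil}

In this section, $\I$ is an int-amplified endomorphism of a normal projective variety $X$ of dimension $d\ge1$.

\begin{theorem}\label{thm-nil}
Let $U\subseteq X_{\reg}$ be a dense Zariski open set and $p:\widetilde U\to U$ a connected topological Galois covering with group $\Gamma$.
Suppose that, for every $n$, the pullback of $p$ by $\I^n:U\cap\I^{-n}(U)\to U$ extends to an unramified covering of $U$.
Then $\Gamma$ is virtually nilpotent.
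\end{theorem}

\begin{proof}
Put $t=\deg\I$.
Take $H$ very ample and let $\omega$ be the Fubini-Study form. It defines the metric and the volume on $U$ and on $\widetilde U$.
Fix a relatively compact ball $B_0\subset\widetilde U$ on which $p$ is injective, and a smooth probability measure $\nu$ supported in $p(B_0)$.

By \eqref{eq-exp}, the rational map induced by $\I$ on a resolution has topological degree larger than its $(d-1)$-th dynamical degree.
Guedj's theorem \cite[Theorem 2.1]{Gue} then says that $t^{-n}(\I^n)^*\nu$ converges weakly to a probability measure $\mu$ which gives no mass to proper subvarieties.
Choose a ball $B\subset U$ and a smooth function $0\le\chi\le1$ with compact support in $B$ such that $\int\chi\,d\mu>0$.

By hypothesis, $\I^n$ lifts to a continuous map $\lambda_n:B\cap\I^{-n}(U)\to\widetilde U$. Define
$$u_n(z):=\sum_{\lambda_n(x)=z}\chi(x)\quad(z\in\widetilde U),\qquad a_{n,z}(\gamma):=u_n(\gamma z)\quad(z\in B_0,\ \gamma\in\Gamma).$$
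The function $a_{n,z}$ is supported on at most $t^n$ elements, and its $\ell^1$-norm is the sum of $\chi$ over $\I^{-n}(p(z))$. Hence, for large $n$,
\begin{equation}\label{eq-mass}
\int_{B_0}\|a_{n,z}\|_1\gtrsim t^n .
\end{equation}

\textbf{Step 1. The gradient of $u_n$ is small.}
Off a proper closed subset, $\I^n$ has $t^n$ local inverse branches $\psi$, and $u_n$ is smooth over this locus.
By a change of variables and \eqref{eq-exp},
$$\int_U\sum_\psi|d(\chi\circ\psi)|^2\asymp\int_B i\,\partial\chi\wedge\overline\partial\chi\wedge((\I^n)^*\omega)^{d-1}\lesssim H\cdot((\I^n)^*H)^{d-1}\lesssim(\theta^2t)^n .$$
As $U$ has finite volume, the Cauchy-Schwarz inequality gives
$$\int_{\widetilde U}|du_n|\le\int_U\sum_\psi|d(\chi\circ\psi)|\lesssim(\theta t)^n .$$
Moreover $u_n\in W^{1,1}_{\mathrm{loc}}(\widetilde U)$, because $u_n$ is bounded and the discarded set is analytic, of real codimension at least $2$.

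\textbf{Step 2. Almost invariant functions on $\Gamma$.}
Let $S$ be a finite symmetric generating set of $\Gamma$.
Take a relatively compact smooth domain $\Omega\subset\widetilde U$ containing $B_0$ and all $sB_0$ with $s\in S$.
The Poincar\'e inequality on $\Omega$ gives
$$\int_{B_0}|u(sz)-u(z)|\lesssim\int_\Omega|du|\qquad(u\in W^{1,1}(\Omega),\ s\in S).$$
Apply this to $u_n\circ\gamma$ and sum over $\gamma\in\Gamma$.
The translates $\gamma\Omega$ have bounded overlap, so
$$\int_{B_0}\sum_{s\in S}\|a_{n,z}(\,\cdot\,s)-a_{n,z}\|_1\lesssim(\theta t)^n .$$
Comparing with \eqref{eq-mass}, we find for each large $n$ some $a=a_{n,z}\ne0$ such that
$\|a(\,\cdot\,s)-a\|_1\le C\theta^n\|a\|_1$ for all $s\in S$. Here $C$ does not depend on $n$.

\textbf{Step 3. Growth.}
Let $\Gamma_r$ be the set of elements of word length at most $r:=\theta^{-n}/(2C)$.
For $\gamma\in\Gamma_r$ we have $\|a(\,\cdot\,\gamma)-a\|_1\le\frac12\|a\|_1$, so $\sum_{\eta\in\Supp a}a(\eta\gamma)\ge\frac12\|a\|_1$.
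Summing over $\gamma\in\Gamma_r$ gives $|\Gamma_r|\le2|\Supp a|\le2t^n$.
So $\Gamma$ has polynomial growth, and it is virtually nilpotent by Gromov's theorem \cite{Gro}.
\end{proof}

\begin{corollary}\label{cor-nil}
The following groups are virtually nilpotent.
\begin{itemize}
\item[(1)] $\pi_1(X_{\reg}\setminus\Delta)$, for any proper closed subset $\Delta$ with $\I^{-1}(\Delta)=\Delta$.
\item[(2)] The monodromy group of any $\I$-stable local system of finite-dimensional vector spaces.
\end{itemize}
\end{corollary}

\begin{proof}
In (1), take $U=X_{\reg}\setminus\Delta$. Then $U\setminus\I^{-n}(U)$ has codimension at least $2$ in the manifold $U$, so every covering extends.
In (2), let $\LL$ be defined on $U$.
The monodromy representation of $(\I^n)^*\LL$ is conjugate to that of $\LL$, so it factors through $\pi_1(U)$.
\end{proof}

\section{Totally Invariant Ramification along the Fibres}

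We begin the proof of Theorem \ref{main-str}.
Case (1) holds if $\dim X\le1$, so we may work in the following situation.

\begin{setup}\label{setup}
Assume that $d:=\dim X\ge2$, and that Cases (2) and (3) of Theorem \ref{main-str} fail for all iterations and all covers.
Among all iterations and covers, choose a quotient $\pi:X\to Y$ with $\dim Y<d$ and $\dim Y$ maximal; $Y$ may be a point.
By Lemma \ref{lem-chow}, we may assume that $X$ and $Y$ are normal and that $\pi$ is equidimensional with connected fibres.
These conditions persist if we iterate, or if we pass to a finite cover of $X$ and take the Stein factorization.
Let $F$ denote a general fibre.

Let $\mathcal M$ be the monoid generated by $f$ and $\I$.
Let $\cR$ be the set of horizontal components of the ramification divisors $R_h$, $h\in\mathcal M$.
Since $R_{h'\circ h}=h^*R_{h'}+R_h$, the components of the preimage of a member of $\cR$ belong to $\cR$.
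\end{setup}

\begin{lemma}\label{lem-dich}
In Setup \ref{setup}, a stable subfield $\K$ of $\C(X)$ either lies in $\C(Y)$ or has transcendence degree $d$.
\end{lemma}

\begin{proof}
Suppose $\K\not\subseteq\C(Y)$.
The stable field $\K\cdot\C(Y)$ has transcendence degree larger than $\dim Y$, hence equal to $d$ by maximality and Lemma \ref{lem-chow}.
If $\K$ had transcendence degree less than $d$, Lemma \ref{lem-chow} would give Case (3).
\end{proof}

\begin{lemma}\label{lem-q}
In Setup \ref{setup}, a resolution $\widetilde F$ of $F$ has $H^1(\widetilde F,\Q)=0$.
\end{lemma}

\begin{proof}
Resolve $X$, and let $\LL$ be the local system of the groups $H^1(\widetilde F,\Q)$ over a dense open subset of $Y$.
Pullback along the fibres gives an injection $h_Y^*\LL\to\LL$ over a smaller open set, so $\LL$ is stable.
Its monodromy group is virtually nilpotent by Corollary \ref{cor-nil}(2).
The identity component of the Zariski closure of this group is semisimple \cite[Corollaire 4.2.9]{Del}.
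So the monodromy is finite, and by Lemma \ref{lem-cover} it becomes trivial after an equivariant finite base change.

Suppose $\LL\ne0$.
By the global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{Del}, the $H^1$ of a resolution of $X$ now surjects onto $H^1(\widetilde F,\Q)$.
So the Albanese map $X\dashrightarrow A$ of this resolution is non-constant on $F$.
It is equivariant, hence generically finite onto its image by Lemma \ref{lem-dich}.
Its normalized graph is a cover of $X$, and this cover maps onto $A$ because its Albanese morphism is surjective.
This is Case (2), a contradiction.
\end{proof}

\begin{proposition}\label{prop-fin}
In Setup \ref{setup}, if $\cR$ is finite, then Case (4) of Theorem \ref{main-str} holds after iteration and passage to a cover.
\end{proposition}

\begin{proof}
The union $\Delta$ of the members of $\cR$ is totally invariant by Lemma \ref{lem-tot}(1).
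Choose a dense open $Y^\circ\subseteq Y_{\reg}$ over which $\pi$ is flat, with normal irreducible fibres $X_y\not\subseteq\Delta$.
The sets $U_y:=(X_y)_{\reg}\setminus\Delta$ form an open set $U\subseteq X$.
After shrinking $Y^\circ$, the map $U\to Y^\circ$ is a topological fibre bundle \cite[Corollaire 5.1]{Ver}.
Put $\Gamma=\pi_1(U_y)$.

\textbf{Step 1. $\Gamma$ is infinite and virtually nilpotent.}
Some $y\in Y^\circ$ is $\I_Y$-periodic. Corollary \ref{cor-nil}(1), applied to $X_y$, shows that $\Gamma$ is virtually nilpotent.

Let $h\in\{f,\I\}$ and let $y$ be general.
The finite map $X_y\to X_{h(y)}$ is unramified in codimension one outside $\Delta$.
By purity it is \'etale over $U_{h(y)}$, and the preimage of $U_{h(y)}$ is an open subset of $U_y$ whose complement has codimension at least $2$.
So $h$ embeds $\pi_1(U_y)$ into $\pi_1(U_{h(y)})$, with index equal to the degree of $X_y\to X_{h(y)}$.
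For $h=\I$ this degree exceeds $1$, because $(\I^*L)^{\dim F}\cdot F>L^{\dim F}\cdot F$ when $L$ and $\I^*L-L$ are ample.
Thus $\Gamma$ is isomorphic to a proper subgroup of itself.

\textbf{Step 2. A cover whose open fibres have positive first Betti number.}
Choose $m$ such that the subgroup $\Gamma^{(m)}$ generated by the $m$-th powers is nilpotent.
It is characteristic and of finite index.
The lattices
$$\Lambda_x:=H_1\big(\pi_1(U_{\pi(x)},x)^{(m)},\Z\big)/\text{torsion}\qquad(x\in U)$$
form a local system $\Lambda$ on $U$. Its rank is positive, since $\Gamma^{(m)}$ is infinite and nilpotent.

A finite index inclusion of finitely generated nilpotent groups induces an isomorphism on $H_1(-,\Q)$.
So Step 1 gives, for $h\in\{f,\I\}$, an injection $\Lambda\to h^*\Lambda$ with finite cokernel over a dense Zariski open set.
Let $\ell$ be an odd prime dividing the order of neither cokernel.
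Then $\Lambda/\ell\Lambda$ is stable.
Let $X'\to X$ be the finite cover constructed from it in Lemma \ref{lem-cover}.

Along $U_y$, the monodromy of $\Lambda$ is the conjugation action of $\Gamma$, which factors through the finite group $\Gamma/\Gamma^{(m)}$.
A component $U'_y$ of the preimage of $U_y$ has fundamental group $\Gamma'\supseteq\Gamma^{(m)}$, the kernel of this action modulo $\ell$.
By Minkowski's lemma, $\Gamma'$ acts trivially on $\Lambda_x$. Hence $H_1(U'_y,\Q)=\Lambda_x\otimes\Q\ne0$.

Replace $X$ by $X'$, $\pi$ by its Stein factorization, and $\Delta$ by its preimage.
Now $U'_y$ is an open subset of $F\setminus\Delta$ whose complement has codimension at least $2$.
By Lemma \ref{lem-q} and the residue sequence, a log smooth compactification of $U'_y$ carries a non-zero homologically trivial divisor supported on the boundary.
A multiple of this divisor is principal, again by Lemma \ref{lem-q}.
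So $F$ has a non-constant rational function whose divisor is supported on $\Delta\cap F$.

\textbf{Step 3. Conclusion.}
The sets of irreducible components of $\Delta\cap X_y$ form a local system of finite sets over a dense open subset of $Y$.
It is stable, since $h$ maps $\Delta\cap X_y$ onto $\Delta\cap X_{h(y)}$.
After the base change given by Lemma \ref{lem-cover}, each of the components $\Delta_1,\dots,\Delta_r$ of $\Delta$ cuts out a prime divisor on $F$.
After iteration, $f^*\Delta_i=a_i\Delta_i$ and $\I^*\Delta_i=b_i\Delta_i$.

Consider the space of $(n_i)\in\Q^r$ such that $\sum n_i\Delta_i\sim_\Q0$ on the generic fibre.
It is non-zero by Step 2: a very general fibre is isomorphic to the geometric generic fibre, compatibly with the $\Delta_i$, and we descend by taking a norm.
It is preserved by the diagonal matrices $(a_i)$ and $(b_i)$, so it contains a common eigenvector, with eigenvalues $a$ and $b$, say.
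Thus there is $u\in\C(X)$ whose divisor has horizontal part $E=\sum n_i\Delta_i\ne0$, with $f^*E=aE$ and $\I^*E=bE$.

The functions $f^*u/u^a$ and $\I^*u/u^b$ have no horizontal zeros or poles, so they lie in $\C(Y)$.
Hence $\C(Y)(u)$ is stable, and $\dim F=1$ by Lemma \ref{lem-dich}.
A horizontal zero and a horizontal pole of $u$ are the two required divisors.
\end{proof}

\section{Bend and Break: Proof of Theorem \ref{main-str}}\label{sec-big}

We use the following form of the theorem of Miyaoka and Shepherd-Barron.

\begin{theorem}[{\cite[Corollary 2.28]{Spi}}]\label{thm-bb}
Let $\F$ be a foliation on a normal projective variety of dimension $d$.
Let $D_1,\dots,D_d$ be nef $\R$-divisors with $D_1\cdots D_d=0$ and $-K_\F\cdot D_2\cdots D_d>0$, and let $M$ be a nef $\Q$-divisor.
Then a general point lies on a rational curve $C$ tangent to $\F$ with
$$D_1\cdot C=0,\qquad M\cdot C\le2d\,\frac{M\cdot D_2\cdots D_d}{-K_\F\cdot D_2\cdots D_d}.$$
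\end{theorem}

In the next three lemmas we are in Setup \ref{setup} and \emph{$\cR$ is infinite}.
Let $\F$ be the foliation defined by $\pi$, and put $\deg_FL:=L\cdot H^{\dim F-1}\cdot F$.

\begin{lemma}\label{lem-big}
There is $c>0$ such that $-K_\F\cdot D_2\cdots D_d\ge c\,H\cdot D_2\cdots D_d$ for all nef classes $D_2,\dots,D_d$.
\end{lemma}

\begin{proof}
Let $k$ be a finitely generated field of definition of $X,\pi,f,\I$.
Each $R_h$ is defined over $k$, so $\cR$ gives infinitely many prime divisors over $k$.
The class group of $X_k$ is finitely generated, by the theorems of Mordell-Weil and N\'eron (see \cite{Kah}).
Hence some non-constant rational function has its divisor supported on $\cR$.
Such functions generate a stable field which is not contained in $\C(Y)$.
By Lemma \ref{lem-dich}, $d$ of them are algebraically independent.
By Kodaira's lemma, there is an effective divisor $E$ supported on $\cR$ with $|E-H|\ne\emptyset$.

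We regard Weil divisors as $(d-1)$-linear forms on $\N^1(X)$.
Let $P$ be the closed convex cone of the forms which are non-negative on nef classes.
By the projection formula, pullback by $h\in\mathcal M$ is induced by the linear automorphism
$$\xi\longmapsto(\deg h)\,\xi\big((h^*)^{-1}\,\cdot\,,\dots,(h^*)^{-1}\,\cdot\,\big),$$
which maps $P$ onto $P$.

Put $N=-K_\F$.
The determinant of $dh:\F\to h^*\F$, defined in codimension one, gives $h^*N\sim N+R'_h$ with $R'_h$ effective.
The horizontal part of $R'_h$ is that of $R_h$.
Indeed, $\pi$ is smooth at the generic point of a horizontal divisor, and $h_Y$ is generically \'etale.
In particular $N-(\I^*)^{-n}N\in P$.
By \eqref{eq-exp}, $(\I^*)^{-n}N\to0$, so $N\in P$.

Let $\Phi$ be the smallest face of $P$ containing $N$.
The face $h^*\Phi$ contains $N+R'_h$, hence it contains $\Phi$ and $R'_h$.
It has the same dimension as $\Phi$, so it equals $\Phi$.
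Therefore $\Phi$ contains all members of $\cR$, then $E$, and then $H$.
As $N$ lies in the relative interior of $\Phi$, we get $N-cH\in P$ for small $c>0$.
\end{proof}

\begin{lemma}\label{lem-nonbig}
A nef class $L$ with $\deg_FL>0$ is big.
\end{lemma}

\begin{proof}
Let $L$ be nef and not big, of numerical dimension $\nu<d$.
Apply Theorem \ref{thm-bb} with $D_1=\dots=D_{\nu+1}=L$ and with $M$ and the remaining $D_i$ equal to $H$.
By Lemma \ref{lem-big}, a general point lies on a curve $C$ with $L\cdot C=0$ and $H\cdot C\le2d/c$.

Curves of bounded degree have finitely many numerical classes. Keep those classes whose curves cover a dense subset of $X$; a big class is positive on each of them.
It follows that the non-big nef classes form a \emph{finite} union of faces of $\Nef(X)$.
The maximal ones are permuted by $f^*$ and $\I^*$, so after iteration each of them is fixed.

Let $\Psi$ be such a maximal face containing $L$, and let $L_0$ be in its relative interior.
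Let $\rho:X\dashrightarrow Z$ be the nef reduction of $L_0$ (\cite{BCE}; see \cite[Theorem 2.9]{CTX} for $\R$-divisors).
This is an almost holomorphic fibration such that a curve $C$ through a very general point lies in a fibre if and only if $L_0\cdot C=0$.
By the first paragraph, $\dim Z<d$.

If $L_0\cdot C=0$, then $\Psi\cdot C=0$, and so $L_0\cdot h_*C=h^*L_0\cdot C=0$.
Thus $h$ maps very general fibres of $\rho$ into fibres, and $\C(Z)$ is stable.
By Lemma \ref{lem-dich}, $\C(Z)\subseteq\C(Y)$.
So a very general fibre of $\pi$ lies in a fibre of $\rho$.
Hence $\deg_FL_0=0$, and therefore $\deg_FL=0$.
\end{proof}

\begin{lemma}\label{lem-rel}
Put $r_n=\deg_F(f^n)^*H$. Then $d_n(f)\lesssim r_n$.
\end{lemma}

\begin{proof}
Let $Y^\circ$ be a dense open set over which $\pi$ is flat with integral fibres.
By the Hodge index theorem, numerical triviality on such a fibre is detected by intersection numbers which are constant in the family.
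So the kernel $N_0$ of $\N^1(X)\to\N^1(X_y)$ does not depend on $y\in Y^\circ$.
Restricting to one fibre, we see that a nef class $L$ has norm $\lesssim\deg_FL$ in $\N^1(X)/N_0$.
Consequently
\begin{equation}\label{eq-vert}
(f^n)^*H\cdot C'\lesssim r_n\,H\cdot C'
\end{equation}
uniformly for all curves $C'$ in fibres over $Y^\circ$.

Put $M_n=(f^*)^{-n}H$. Apply Theorem \ref{thm-bb} with $D_1=0$ and $M=D_2=\dots=D_d=M_n$.
We get a curve $C$ in a general fibre with
$$M_n\cdot C\le\frac{2d}{c}\cdot\frac{M_n^d}{H\cdot M_n^{d-1}}=\frac{2d}{c}\cdot\frac{H^d}{d_n(f)}.$$
Choose a curve $C'$ with $f^n(C')=C$. It lies in a fibre over $Y^\circ$, so \eqref{eq-vert} gives
$$M_n\cdot C\ge\frac{M_n\cdot C}{H\cdot C}=\frac{H\cdot C'}{(f^n)^*H\cdot C'}\gtrsim\frac1{r_n}.$$
The two estimates prove the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-str}]
By Proposition \ref{prop-fin}, we may assume that we are in Setup \ref{setup} with $\cR$ infinite.
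The closed convex hull $Q$ of the classes $(f^n)^*H/d_n(f)$ is a compact set of nef classes.
By Lemma \ref{lem-rel}, $\deg_F$ is positive on $Q$. So $Q$ consists of big classes, by Lemma \ref{lem-nonbig}.
Hence
$$(\deg f)^nH^d=((f^n)^*H)^d\asymp d_n(f)^d .$$
It follows that $\delta_f^d=\deg f$ and $d_n(f)\asymp\delta_f^n$.
A limit point $D$ of the Ces\`aro means of $(f^n)^*H/\delta_f^n$ is a positive multiple of a class in $Q$, and $f^*D\equiv\delta_fD$.
So $f^d$ has a big eigenclass with the integer eigenvalue $\deg f$.
If $\delta_f>1$, this implies that $f^d$ is polarized \cite[Proposition 1.1]{MZ18}. Thus Case (1) holds.
\end{proof}

\section{Invariant Subvarieties}

\begin{definition}
A surjective endomorphism $f$ of a projective variety $W$ is \emph{standard} if either $\delta_f=1$ or the following holds after iteration.
Some cover of $W$ has a quotient $Z$ with $d_n(f_Z)\asymp d_n(f)$, such that $f_Z$ is polarized or $Z$ is an abelian variety.
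\end{definition}

This definition involves $f$ alone, and so do the three lemmas below. The goal of this section is the following.

\begin{theorem}\label{thm-std}
Let $X$ be a projective variety admitting an int-amplified endomorphism, and let $f$ be a surjective endomorphism of $X$.
Then $f|_W$ is standard for every $f$-invariant closed subvariety $W$.
\end{theorem}

\begin{lemma}\label{lem-lift}
If $V$ is a quotient of $W$ with $d_n(f_V)\asymp d_n(f)$, and $f_V$ is standard, then $f$ is standard.
\end{lemma}

\begin{proof}
Let $V'\to V$ be a cover.
The finitely many components of $W\times_VV'$ which dominate $W$ are generically finite over $W$ and dominate $V'$.
The endomorphism sends each of them to another one, so one is periodic.
After iteration, its normalization is a cover of $W$ with quotient $V'$.
\end{proof}

A surjective endomorphism $f$ of an abelian variety $A$ is a translate of an isogeny $\beta$.
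Writing classes as Hermitian forms, we have $d_n(f)\asymp\|\beta^n|_{H_1(A,\R)}\|^2$.

\begin{lemma}\label{lem-ab}
With this notation, let $W\subseteq A$ be an $f$-invariant subvariety.
\begin{itemize}
\item[(1)] If $W-W$ generates $A$, then $d_n(f|_W)\asymp d_n(f)$.
\item[(2)] If no eigenvalue of $\beta$ on $H_1(A,\C)$ is a root of unity, then $W$ is a translate of an abelian subvariety.
\item[(3)] $f|_W$ is standard.
\end{itemize}
\end{lemma}

\begin{proof}
The smallest translate of an abelian subvariety containing $W$ is invariant. So we may assume throughout that $W-W$ generates $A$.

(1) For large $k$, the alternating sum makes $(A,\beta)$ a quotient of $W^{2k}$. Apply Lemma \ref{lem-deg}.

(2) The identity component $B$ of the stabilizer of $W$ is $\beta$-invariant, and $W/B$ is of general type \cite[Theorem 10.9]{Uen}.
So $f$ has finite order on $W/B$, and $\beta$ has finite order on $A/B$. Hence $A/B=0$.

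(3) Assume $\delta_f>1$.
Let $P$ be the characteristic polynomial of $\beta$ with its cyclotomic factors removed, and put $Z=A/P(\beta)A$.
Then $d_n(f_Z)\asymp d_n(f)\asymp d_n(f|_W)$, and $W$ maps onto $Z$ by (2).
\end{proof}

\begin{lemma}\label{lem-two}
Let $W$ be normal, and let $\pi:W\to T$ be a quotient map with connected fibres and $\dim T=\dim W-1$.
Suppose there are two distinct totally invariant horizontal prime divisors $\Delta_1,\Delta_2$.
Then $d_n(f)\asymp d_n(f_T)$, or $f$ is standard.
\end{lemma}

\begin{proof}
Let $a=\deg f/\deg f_T$, and let $m_i$ be the degree of $\Delta_i$ on a general fibre.
Comparing degrees on fibres gives $f^*\Delta_i=a\Delta_i$.
For a sufficiently ample $H_T$, the divisor $\Delta_1+\pi^*H_T$ is big.
So $d_n(f)\asymp a^n+d_n(f_T)$.
We may therefore assume that
$$d_n(f_T)=o(a^n),\qquad d_n(f)\asymp a^n,\qquad a=\delta_f>1 .$$
The maps induced by $f$ between general fibres are then ramified, so these fibres have genus $0$ by the Hurwitz formula.
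Hence $E:=m_2\Delta_1-m_1\Delta_2\sim G_1-G_2$ for some effective vertical divisors $G_i$.
We claim that $E$ is torsion in $\Cl(W)$.

Let $\sigma:\widetilde W\to W$ be a resolution on which $k\sigma^*H$ minus an effective exceptional divisor is ample, for some $k$.
Let $\mathcal N$ be the quotient of $\N^1(\widetilde W)$ by the span of the exceptional divisors.
Strict transform defines a homomorphism $\Cl(W)\to\mathcal N$, $G\mapsto[G]$.
If $G$ is effective, the degree of its strict transform with respect to the above ample divisor is at most $k^{\dim W-1}\deg_HG$. So $\|[G]\|\lesssim\deg_HG$.
Each $G_i$ is bounded by the pullback of an ample divisor on $T$. Therefore
$$a^n\|[E]\|=\|[(f^n)^*G_1]-[(f^n)^*G_2]\|\lesssim d_n(f_T)=o(a^n),$$
and $[E]=0$.

Let $\alpha:W_{\reg}\to A$ be given by the Albanese morphism of $\widetilde W$.
We have shown that $jE\sim\alpha^*\xi$ for some $j\ge1$ and $\xi\in\Pic^0(A)$.
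The characteristic polynomial $P$ of $f_A^*$ on $H^1(A,\Z)$ satisfies $P(f_A^*)=0$ on $\Pic^0(A)$, so $P(a)jE\sim0$.
By Lemmas \ref{lem-deg} and \ref{lem-ab}(1), $\delta_{f_A}\le\delta_f=a$.
So the roots of $P$ have modulus at most $\sqrt a<a$, and $P(a)\ne0$. This proves the claim.

Take $w\in\C(W)$ whose divisor is a positive multiple of $E$.
Then $f^*w=cw^a$ for a constant $c$.
The normalized graph of $w$ is a cover of $W$ with the polarized quotient $(\PP^1,z\mapsto cz^a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-std}]
We use induction on $\dim X$. Let $\I$ be int-amplified.
If $W$ lies in a proper closed subset invariant under both $f$ and $\I$, then after iteration the induction hypothesis applies to a component of that subset.
So we may always assume that
\begin{equation}\label{eq-gen}
W\text{ lies in no proper closed subset invariant under both $f$ and $\I$.}
\end{equation}

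Let $\sigma:X'\to X$ be the cover given by Theorem \ref{main-str}.
By \eqref{eq-gen} and Lemma \ref{lem-tot}(2), $W\not\subseteq\sigma(\Exc(\sigma))$.
So the components of $\sigma^{-1}(W)$ dominating $W$ are generically finite over $W$, and one of them is $f$-periodic.
It suffices to treat that component.
Hence we may assume that $X$ itself is in one of the four cases, and again that \eqref{eq-gen} holds.

Case (1) passes to $f|_W$.
In Cases (2) and (3), the given morphism is generically finite on $W$, by \eqref{eq-gen} and Lemma \ref{lem-tot}(2).
In Case (2) we conclude by Lemmas \ref{lem-ab}(3) and \ref{lem-lift}.
In Case (3), the image of $W$ in $Y$ or in $Z$ has the same degree growth as $W$, by Lemma \ref{lem-deg}(3). We conclude by induction and Lemma \ref{lem-lift}.

In Case (4), write $\pi:X\to Y$.
Let $Y_1$ be the set of $y$ such that $X_y$ is reducible or meets $\Delta_1\cap\Delta_2$.
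It is not dense, and $h_Y^{-1}(Y_1)\subseteq Y_1$ by Lemma \ref{lem-tot}(3).
By Lemma \ref{lem-tot}(1) and \eqref{eq-gen},
$$W\not\subseteq\Delta_1\cup\Delta_2\cup\pi^{-1}(\overline{Y_1}).$$
By induction, the endomorphism of $\pi(W)$ is standard.
If $\dim W=\dim\pi(W)$, apply Lemma \ref{lem-lift}.

Otherwise a general fibre of $W\to\pi(W)$ is a whole irreducible fibre $X_y$.
It meets $\Delta_1$ and $\Delta_2$ in disjoint non-empty finite sets.
Let $W^\nu$ be the normalization of $W$, and let $W^\nu\to T\to\pi(W)$ be the Stein factorization.
The preimages of $\Delta_1$ and $\Delta_2$ in $W^\nu$ are totally invariant under $f$, and they contain distinct horizontal prime divisors.
After iteration, these two divisors are totally invariant.
Lemmas \ref{lem-two} and \ref{lem-lift} finish the proof.
\end{proof}

\section{Quotients of Invariant Subvarieties}\label{sec-quot}

In this section only $f$ acts.
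We call an endomorphism of a positive-dimensional variety \emph{pure} if it is polarized, or if it is an isogeny $\beta$ of an abelian variety with $\delta_\beta>1$ and $P(\beta)=0$ for some irreducible $P\in\Z[t]$.
Powers of a pure endomorphism are pure.
Its periodic points are dense; in the abelian case, take the torsion points of order prime to $\deg\beta$.

If $f$ is standard and $\delta_f>1$, then after iteration some cover has a pure quotient with the same dynamical degree.
Indeed, in the abelian case let $P$ be the minimal polynomial of an eigenvalue of $\beta$ of maximal modulus, pass to $Z/P(\beta)Z$, and take a fixed point as the origin. A fixed point exists because $P(1)\ne0$.

\begin{theorem}\label{thm-quot}
Let $X$ and $f$ be as in Theorem \ref{thm-std}.
Let $V$ be a quotient of a cover of an $f$-invariant subvariety, and suppose $\delta_{f_V}>1$.
Then, after iteration, some cover of $V$ has a pure quotient with the same dynamical degree as $f_V$.
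\end{theorem}

\begin{proof}
Consider all covers $W$ of $f$-periodic subvarieties of $X$ which, after iteration, have $V$ as a quotient.
Choose one of minimal dimension, with the morphisms $\sigma:W\to X$ and $\varphi:W\to V$.
By Theorem \ref{thm-std}, we may assume that $W$ has a pure quotient $\psi:W\to Z$ with $\delta_{f_Z}=\delta_{f_W}\ge\delta_{f_V}$.
Replacing $V$ by a finite cover, we may also assume that the general fibres of $\varphi$ are irreducible.

\textbf{Step 1. The morphism $(\varphi,\psi):W\to V\times Z$ is not surjective.}
Otherwise $\psi^{-1}(z)\setminus\Exc(\sigma)$ dominates $V$ for general $z$.
We may take $z$ periodic, and then fixed after iteration.
The descending chain $f^k(\psi^{-1}(z))$ stabilizes at a closed set whose components are periodic.
Since $\Exc(\sigma)$ is totally invariant, one of these components dominates $V$ and is not contained in $\Exc(\sigma)$.
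Its normalization is a cover of its image in $X$. This contradicts the minimality of $\dim W$.

So, for general $v\in V$, the set $Z_v:=\psi(\varphi^{-1}(v))$ is a \emph{proper} subvariety of $Z$.
These subvarieties cover a dense subset of $Z$, and $f_Z(Z_v)=Z_{f_V(v)}$.
Let $W_k\subseteq Z^k$ be the closure of the union of the $(Z_v)^k$.
It is irreducible and invariant under the diagonal action of $f_Z$.
By Lemma \ref{lem-deg}, it suffices to find a pure quotient of a cover of $V$ with dynamical degree $\delta_{f_Z}$.

\textbf{Step 2. The polarized case.}
The rational map $v\mapsto[Z_v]$ to the Chow variety of $Z$ is non-constant.
It defines a stable subfield of $\C(V)$, because $Z_v$ determines $Z_{f_V(v)}$.
Let $V_1$ be the quotient given by Lemma \ref{lem-chow}.
Then $\dim V_1>0$, and $V_1$ parametrizes the $Z_v$ in a generically finite way.

Let $T_k\subseteq V_1\times Z^k$ be the closure of the set of $(v,z_1,\dots,z_k)$ with $v$ general and all $z_i\in Z_v$.
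It is irreducible and invariant.
For large $k$, a general $Z_v$ is the only member of the family containing $k$ general points of it.
So $T_k\to W_k$ is generically finite.
The endomorphism of $W_k$ is polarized, with dynamical degree $\delta_{f_Z}$.
This property lifts along generically finite morphisms and descends to quotients of positive dimension \cite[Theorem 3.11 and Corollary 3.12]{MZ18}.
So it holds for $V_1$.

\textbf{Step 3. The abelian case.}
Let $B\subseteq Z$ be the abelian subvariety generated by the sets $Z_v-Z_v$ for general $v$. It is invariant.
By Lemma \ref{lem-ab}(2), $W_k$ is a translate of an abelian subvariety of $Z^k$.
This subvariety contains each $Z_v-Z_v$ in each coordinate, hence it contains $B^k$.
Thus $k\dim B\le\dim V+k\dim Z_v$ for all $k$, and $B\ne Z$.

Now $v\mapsto Z_v\bmod B$ is an equivariant dominant rational map $V\dashrightarrow Z/B$.
The isogeny of $Z/B\ne0$ is annihilated by the same irreducible polynomial as $f_Z$.
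So it is pure, with dynamical degree $\delta_{f_Z}$. We conclude by taking the normalized graph.
\end{proof}

\section{Heights: Proofs of Theorems \ref{main-sub} and \ref{main-quot}}

We return to $\Qb$.
If the given data are defined over $\Qb$, then the covers and quotients in Theorems \ref{thm-std} and \ref{thm-quot} may be taken over $\Qb$.
To see this, spread them out to flat families over a $\Qb$-variety and take a general closed fibre.
Polarizations and abelian varieties specialize, and the intersection numbers $d_n$ are constant in the family.

We use two standard facts (cf.~\cite[Part B]{HS}).
For a rational map $\varphi:X\dashrightarrow Y$, we have $h_Y\circ\varphi\lesssim h_X$ on the domain of $\varphi$.
For a finite morphism, $h_Y\circ\varphi\asymp h_X$.
By the Stein factorization, a generically finite surjection $\sigma:X'\to X$ with $X'$ normal therefore satisfies
\begin{equation}\label{eq-ht}
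h_{X'}\lesssim h_X\circ\sigma\quad\text{outside }\Exc(\sigma).
\end{equation}

\begin{lemma}\label{lem-ht}
Let $f$ be a surjective endomorphism of a projective variety $Z$ with $\delta_f>1$.
\begin{itemize}
\item[(1)] Every $z\in Z(\Qb)$ satisfies $h_Z(f^n(z))\lesssim d_n(f)$.
\item[(2)] If $f$ is polarized or $Z$ is an abelian variety, then $h_Z(f^n(z))\gtrsim d_n(f)$ for all $z\in Z(K,e)$ outside a proper closed subset.
\end{itemize}
\end{lemma}

\begin{proof}
(1) We may assume $Z$ normal.
A numerically trivial divisor has height $O(\sqrt{h_Z})$, since a multiple of it comes from $\Pic^0$ of an abelian variety.
Let $\mathbf h$ be the vector of heights of a basis of $\N^1(Z)$.
Then $\mathbf h\circ f=M\mathbf h+O(\sqrt{h_Z})$, where the matrix $M$ satisfies $\|M^n\|\asymp d_n(f)\asymp n^l\delta_f^n$.
Choose $\delta_f<\lambda<\delta_f^2$. Since $\alpha_f(z)<\lambda$,
$$\|\mathbf h(f^n(z))\|\lesssim\|M^n\|+\sum_{j<n}\|M^{n-1-j}\|\lambda^{j/2}\lesssim n^l\delta_f^n .$$

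(2) For polarized $f$, the canonical height vanishes at only finitely many points of $Z(K,e)$.

Let $Z$ be abelian and let $\beta$ be the linear part of $f$.
Among the eigenvalues of $\beta$ of modulus $\sqrt{\delta_f}$, take one with a Jordan block of maximal size $k+1$, and let $P$ be its minimal polynomial.
Then $d_n(f)\asymp n^{2k}\delta_f^n$.
Pass to $Z/P(\beta)^{k+1}Z$ and take a fixed point as the origin.
So we may assume that $f=\beta$ has minimal polynomial $P^{k+1}$.

There are finitely many torsion points of bounded degree, and $P(\beta)^k\ne0$.
So $P(\beta)^kz$ is non-torsion for all $z\in Z(K,e)$ outside a proper closed subset.
For such $z$, the module $\Q[\beta]z\subseteq Z(\Qb)\otimes\Q$ is isomorphic to $\Q[t]/(P^{k+1})$.
The N\'eron-Tate height $\hat h$ is a positive definite quadratic form on its real span.
Therefore $\hat h(\beta^nz)\asymp\|t^n\bmod P^{k+1}\|^2\asymp n^{2k}\delta_f^n$.
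\end{proof}

\begin{proof}[Proof of Theorem \ref{main-sub}]
The upper bound is Lemma \ref{lem-ht}(1).
For the lower bound we may iterate $f$, because $h_X\circ f\asymp h_X$, and we may enlarge $K$.
Take a cover $\sigma:W'\to W$ and a quotient $\psi:W'\to Z$ as given by Theorem \ref{thm-std}.

A point $x\in W(K,e)$ outside $\sigma(\Exc(\sigma))$ has a preimage $x'$ of bounded degree.
The orbit of $x'$ avoids $\Exc(\sigma)$, by Lemma \ref{lem-tot}(2).
If $x$ lies outside a further proper closed subset, then \eqref{eq-ht} and Lemma \ref{lem-ht}(2) give
$$h_X(f^n(x))\gtrsim h_{W'}(f^n(x'))\gtrsim h_Z(f_Z^n(\psi(x')))\gtrsim d_n(f_Z)\asymp d_n(f|_W).$$
A dense orbit is defined over one number field and leaves every proper closed subset, so KSC follows.
If $\delta_{f|_W}=1$, KSC is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-all}]
(1) The closures of the sets $\{f^n(x)\mid n\ge k\}$ stabilize, for large $k$, at an invariant closed set $O$.
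Let $W$ be a component of $O$ containing $f^k(x)$, and let $s$ be its period.
If $W_0\subseteq W$ is the closure of the $f^s$-orbit of $f^k(x)$, then $O=\bigcup_{j<s}f^j(W_0)$.
So $\dim W_0=\dim O$ and $W_0=W$. Now apply Theorem \ref{main-sub} to $f^s|_W$.

(2) Let $S$ be the closure in question. Then $f(S)\subseteq S$, and $f^k(S)$ is invariant for large $k$.
Each component $W$ of $f^k(S)$ has some period $s$, and contains a dense set of points of $X(K,e)$ with $\alpha_f\le t$.
By Theorem \ref{main-sub}, $\delta_{f^s|_W}\le t^s$.
Hence $\alpha_f\le t$ on all of $f^k(S)$, and so on $S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-quot}]
Let $y_n=g^n(y)$ be a well defined dense orbit.
We have $\limsup h_V(y_n)^{1/n}\le\delta_g$; see \cite{Mat}, and \cite[Proposition 3.11]{JSXZ} for singular $V$.
So we may assume $\delta_g>1$, and it suffices to show that $h_V(y_n)\gtrsim\delta_g^n$.

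Apply Lemma \ref{lem-chow} to $\varphi^*\Qb(V)$, and then Theorem \ref{thm-quot}.
Dynamical degrees are unchanged by generically finite rational maps \cite{DN}.
We obtain an integer $s\ge1$, a pure endomorphism $f_Z$ of some $Z$ with $\delta_{f_Z}=\delta_g^s$, and a subvariety $C\subseteq V\times Z$ with the following properties.
It is generically finite over $V$, it dominates $V$ and $Z$, and $g^s\times f_Z$ maps $C$ into $C$ wherever it is defined.
By \eqref{eq-ht}, there is a dense open $V^\circ\subseteq V$ over which $C$ is finite and $h_Z(z)\lesssim h_V(v)$ for $(v,z)\in C$.

By density and Lemma \ref{lem-ht}(2), there is $(y_{n_0},z)\in C$ with $h_Z(f_Z^m(z))\gtrsim\delta_g^{sm}$.
Put $v_m=y_{n_0+sm}$. Then $(v_m,f_Z^m(z))\in C$, so
\begin{equation}\label{eq-low}
h_V(v_m)\gtrsim\delta_g^{sm}\quad\text{whenever }v_m\in V^\circ .
\end{equation}

We claim that the set of such $m$ has bounded gaps.
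Otherwise the closures of the sets $\{v_m\mid v_m,\dots,v_{m+k}\notin V^\circ\}$ stabilize, for large $k$, at a non-empty proper closed set $\Sigma$.
Then $g^s$ maps $\Sigma$ into $\Sigma$ wherever it is defined.
So a tail of $(v_m)$ lies in $\Sigma$, and $(y_n)$ is not dense. This contradiction proves the claim.

Since $h_V(y_{n+1})\lesssim h_V(y_n)$, the claim and \eqref{eq-low} give $h_V(y_n)\gtrsim\delta_g^n$ for all $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-fun}]
The functions $u\circ f^j$ generate a stable subfield of $\Qb(W)$, and those with $j\le k$ suffice for some $k$.
Let $\varphi:W'\to V$ be given by Lemma \ref{lem-chow}, and put $g=f_V$.
Let $E$ be the polar divisor of $u$ on $V$.
Then $\sum_{j\le k}(g^j)^*E$ is big, so $\sum_{j\le k}\deg(u\circ f^{n+j})\asymp d_n(g)$.
Hence the right side of the formula is $\delta_g$.

Lift $x$ to $W'$, and let $y$ be its image in $V$. By Theorem \ref{main-quot}, $\alpha_g(y)=\delta_g$.
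Since $\varphi$ is equidimensional, the polar set of $u$ on $W'$ is $\varphi^{-1}(\Supp E)$.
So if $u$ is regular at $f^n(x)$, then it is regular at $g^n(y)$, and $h_{\PP^1}(u(f^n(x)))\lesssim h_V(g^n(y))$.
Conversely, \eqref{eq-ht} gives $h_V\lesssim\sum_{j\le k}h_{\PP^1}\circ u\circ g^j$ on a dense open subset of $V$.
The orbit of $x$ visits every dense open subset of $W$ infinitely often.
So the left side is also $\delta_g$.
\end{proof}

\end{document}
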